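\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,stmaryrd,esint,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Mcal}{\mathcal M}
\newcommand{\Pcal}{\mathcal P}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Ccal}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\newcommand{\Sing}{\mathrm{Sing}}

\title[Uniqueness of the fine blow-up mod$(q)$]{Structure of mod$(q)$ area-minimizing hypercurrents near flat singularities: uniqueness of the fine blow-up in every dimension}
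\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an $m$-dimensional mod$(q)$ area-minimizing current of codimension one has a unique fine blow-up at every flat singular point, for every $m\ge2$. Relative to the center manifold, its sheets agree to leading order with constant multiples of one homogeneous harmonic polynomial on each nodal domain. This was known for $m=2$. The convergence has a power rate when the polynomial has no critical points away from the origin. We also show that a power rate can fail for the linearized problem whenever $m\ge3$ and $q\ge6$ is even.
\end{abstract}

\maketitle

\section{Introduction}

We study area-minimizing currents mod$(q)$ of codimension one at their \emph{flat singular points}, the singular points at which some tangent cone is a plane with multiplicity. These currents solve Plateau's problem with coefficients in $\mathbb Z_q$. Unlike integral minimizers, they may contain junctions where several sheets meet along a common boundary. Our terminology is that of \cite{DLHMS,DLHMSlin}.

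The regularity theory begins with Federer \cite{Fed} for $q=2$, Taylor \cite{Tay} for $q=3$ and White \cite{Wh79} for $q=4$. By \cite{Wh86}, flat singular points occur in codimension one only if $q=2Q\ge4$, and their density is $Q$. The following facts are known in every dimension $m$.
\begin{itemize}
\item[(1)] The tangent plane at a flat singular point is unique \cite{MW,DLHMSS2}.
\item[(2)] After subtracting a center manifold and normalizing, the rescalings of the current subconverge to homogeneous Dir-minimizers, the \emph{fine blow-ups}. Each of these is built from a harmonic polynomial \cite{DLHMSS}.
\item[(3)] The set $\Sing_f(T)$ of flat singular points has dimension at most $m-2$ and is countably $(m-2)$-rectifiable \cite{DLHMSS,Sk}; see also \cite{DMS,KMW}.
\end{itemize}
Statement (2) leaves open whether the fine blow-up depends on the sequence of scales. Skorobogatova, Spolaor and Stuvard \cite{SSS} showed that for $m=2$ it does not, and that it is approached at a power rate. From this they deduced that the current is a $C^{1,\alpha}$-perturbation of its graph. Their argument uses that nodal domains on a circle are arcs. For $m\ge3$ the nodal set of the polynomial can be singular along rays, and its nodal domains can merge under arbitrarily small perturbations.

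To our knowledge, uniqueness at every point was available for $m\geq 3$ only when the current splits into smooth minimal graphs. This happens for $q=4$ \cite{Wh79}, and when all junctions are immersed \cite{MS}. For branch points of classical Dir-minimizers and of integral currents, asymptotics at $\mathcal H^{m-2}$-almost every point are due to Krummel and Wickramasekera \cite{KW17,KW26}. Here we remove the restriction on the dimension from the uniqueness theorem of \cite{SSS}, with no exceptional set and no hypothesis on the blow-up.

\begin{assumption}\label{a:main}
Let $m\ge2$ and $q=2Q\ge4$. Let $\Sigma\subset\R^{m+n}$ be a complete $(m+1)$-dimensional submanifold of class $C^{3,\kappa}$, and let $T$ be an $m$-dimensional representative mod$(q)$ which is area-minimizing mod$(q)$ in an open subset of $\Sigma$. Let $z$ be an interior flat singular point. Let $\Mcal$ and $N$ be the center manifold and the normal approximation of \cite{DLHMSS}. We regard $N$ as an $\mathscr A_Q(\R)$-valued map on $T_z\Mcal\simeq\R^m$, as explained in Section \ref{s:prelim}.
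\end{assumption}

\begin{theorem}\label{t:main}
Under Assumption \ref{a:main}, there are an integer $k\ge2$, a homogeneous harmonic polynomial $p\ne0$ of degree $k$ and, for each component $O$ of $\{p\ne0\}$, numbers $c_{O,1}\le\dots\le c_{O,Q}$ with $\sum_ic_{O,i}=0$ and $\sum_ic_{O,i}^2=1$, with the following property. The map
\[
v(x)=\Big(\sum_{i=1}^Q\llbracket c_{O,i}|p(x)|\rrbracket,\ \operatorname{sign}p(x)\Big),\qquad x\in O,
\]
and its graph $\mathbf G$ over $\Mcal$ satisfy, for all small $r$,
\begin{equation}\label{e:main}
\int_{B_r}\mathcal G_s(N,v)^2+\int_{\mathbf B_r(z)}\dist^2(\cdot,\mathbf G)\,d\|T\|\le C\varpi(r)^2r^{m+2k}.
\end{equation}
Here $\varpi(r)=\exp\big(-c\sqrt{\log\log(1/r)}\big)$ and $c=c(m,Q,k)>0$. In particular the fine blow-up at $z$ is unique.

If $\nabla p\ne0$ on $\R^m\setminus\{0\}$, then \eqref{e:main} holds with $\varpi(r)=r^\alpha$ for some $\alpha>0$.
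\end{theorem}

The last hypothesis always holds for $m=2$. In that case we recover the decay from which the structure theorem of \cite{SSS} is derived. Since Theorem \ref{t:main} holds at every point, it also sharpens (3).

\begin{corollary}\label{c:strata}
The whole interior flat singular set of $T$ is contained in countably many $C^1$ submanifolds of dimension $m-2$. Moreover, near $z$, the flat singular points whose polynomial is invariant along a subspace of dimension exactly $j$ are contained in countably many $C^1$ submanifolds of dimension $j$.
\end{corollary}

Our second main result shows that the power decay found in dimension two does not persist in higher dimensions, even for the linearized problem.

\begin{theorem}\label{t:slow}
Let $m\ge3$ and $Q\ge3$. There is a Dir-minimizer $u:B_1\to\mathscr A_Q(\R)$ with zero average and with frequency $2$ at the origin, such that $r^{-2}u(r\,\cdot)$ converges to some $v\not\equiv0$ and
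\[
\lim_{r\downarrow0}r^{-\alpha}\big\|\mathcal G_s(r^{-2}u(r\,\cdot),v)\big\|_{L^2(B_1)}=\infty\qquad\text{for every }\alpha>0.
\]
\end{theorem}

\begin{remark}
We do not claim that $\varpi$ is optimal, and we do not construct a current with the behavior of Theorem \ref{t:slow}. Nor do we assert that $T$ is a $C^1$-perturbation of $\mathbf G$ when $m\ge3$. Such a statement fails already for harmonic functions: $x_1x_2+\operatorname{Re}(x_3+ix_1)^4$ has one critical point in $\R^3$, while the nodal set of its blow-up is singular along a line.
\end{remark}

\section{Strategy of proof and structure of article}

Section \ref{s:prelim} recalls the results we use. In Section \ref{s:almost} we show that, at scale $r$, the average-free part of $N$ is within a power of $r$ of a Dir-minimizer. In Section \ref{s:decay} we state the key estimate, an inequality of \L ojasiewicz type for Dir-minimizers. We deduce Theorem \ref{t:main} and Corollary \ref{c:strata} from it by the scheme of \L ojasiewicz and Simon \cite{Sim}.

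The links of the blow-ups are singular, so we cannot prove the key estimate by Simon's finite-dimensional reduction. We use a test function instead. The signed norm $h$ of a minimizer solves $\Delta h=\nu$, where $\nu$ has the sign of $h$. If the minimizer is nearly homogeneous, then $\nu$ is nearly orthogonal to the harmonic polynomials of degree $k$. On the other hand, $\nu$ concentrates in the thin necks of the nodal domains of the closest such polynomial $P$. A small variation $R$ of $P$ which widens all these necks at once has a large pairing with $\nu$. We make this precise by solving
\[
R+X\cdot\nabla P\approx P\log(1/|P|)
\]
with a vector field $X$ whose gradient is nearly nonnegative.

Section \ref{s:var} contains the variational estimates, and Section \ref{s:field} constructs $R$ and $X$. The field $X$ is a relative of the Lipschitz vector fields of Mostowski \cite{Mos} and Parusi\'nski \cite{Par}. To obtain the sign of its gradient we build it from resolution of singularities and the finiteness principle of Fefferman and Shvartsman \cite{FS}. Section \ref{s:loj} proves the key estimate, and Section \ref{s:slow} proves Theorem \ref{t:slow}.

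\section{Notation and preliminaries}\label{s:prelim}

We write $B_r$ for balls in $\R^m$ and $\mathbf B_r$ for balls in $\R^{m+n}$. The symbols $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(B_1)$. For a fixed integer $k\ge2$, $\Pcal_k$ is the space of homogeneous harmonic polynomials of degree $k$, and
\[
u_r(x)=r^{-k}u(rx),\qquad \dot u=x\cdot\nabla u-ku,\qquad\text{so that}\quad r\partial_ru_r=\dot u_r.
\]

\subsection{The linear theory}
Set
\[
Y^+=\Big\{a\in\R^Q:a_1\le\dots\le a_Q,\ \sum_ia_i=0\Big\},\qquad Y=Y^+\cup(-Y^+).
\]
A special $Q$-point $(\sum_i\llbracket t_i\rrbracket,\pm1)$ with $t_1\le\dots\le t_Q$ is determined by its average $\eta$ and by $\pm(t_i-\eta)_i\in Y$. This identification is bi-Lipschitz. The Dirichlet energy of the pair $(\eta,u)$ is $\int Q|\nabla\eta|^2+|\nabla u|^2$.

The length metric $d_Y(a,b)$ equals $|a-b|$ if $a,b$ lie in the same half of $Y$, and $|a|+|b|$ otherwise. Since $a\cdot b\ge0$ on $Y^+$, it is comparable to $|a-b|$. The space $Y$ consists of two convex cones glued at their vertices. It is CAT(0), and it is a Lipschitz retract of $\R^Q$.

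A \emph{minimizer} is a map $u\in W^{1,2}(B;Y)$ which minimizes $\int|\nabla u|^2$ among maps with its trace. Thus minimizers are the special Dir-minimizers with zero average. We set $h=\pm|u|$ where $u\in\pm Y^+$. Where $u\ne0$ we put
\[
\omega=u/h\in Y^+,\qquad V=|\nabla\omega|^2,\qquad \nu=hV,
\]
so that $|\nabla u|^2=|\nabla h|^2+h^2V$. We use the following facts about minimizers $u\not\equiv0$.

\begin{itemize}
\item[(D1)] \cite[Theorem 3.1]{DLHMSS}. The map $u$ is locally Lipschitz, with the usual interior estimate, and harmonic in $\{u\ne0\}$. Outside a closed set of dimension at most $m-2$, the set $\{u=0\}$ is a $C^{1,\alpha}$ hypersurface separating $\{h>0\}$ from $\{h<0\}$. The map $u$ is $C^{1,\alpha}$ up to it from both sides, and $|\nabla u|$ is continuous across it.
\item[(D2)] \cite{DLHMSlin}. We have $\Delta|u|^2=2|\nabla u|^2$ and $\dv(\nabla u^T\nabla u-\frac12|\nabla u|^2I)=0$, and Almgren's frequency is monotone. Sequences of minimizers bounded in $L^2$ subconverge to minimizers, locally uniformly and in $W^{1,2}_{\rm loc}$.
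\item[(D3)] \cite[Theorems 2.11 and 3.6]{DLHMSS}. The frequency at a zero of $u$ is a positive integer. If $u$ is $k$-homogeneous, then $u=pc$, where $p\in\Pcal_k$ and $c$ is a unit vector of $Y^+$ on each component of $\{p\ne0\}$. Conversely, such maps are minimizers, because $|\nabla u|\ge|\nabla h|$ for every competitor.
\item[(D4)] \cite[Sections 2.2 and 2.4]{KS}. Minimizers with a given trace exist. If $\tilde u$ has the same trace as $u$, then $\int|\nabla d_Y(\tilde u,u)|^2\le2\int(|\nabla\tilde u|^2-|\nabla u|^2)$. If $u$ and $u'$ are minimizers, then $d_Y(u,u')^2$ is subharmonic.
\end{itemize}
By (D2), the Weiss energy $W(r)=r^{2-m-2k}\int_{B_r}|\nabla u|^2-kr^{1-m-2k}\int_{\partial B_r}|u|^2$ satisfies
\begin{equation}\label{e:weiss}
W(r)=r^{1-m-2k}\int_{\partial B_r}u\cdot\dot u,\qquad W'(r)=2r^{-m-2k}\int_{\partial B_r}|\dot u|^2.
\end{equation}
Integrating in the radius gives $(r\partial_r)^2\|u_r\|^2=4\|\dot u_r\|^2$. Hence, with $r=\exp t$, the functions $f(t)=\log\|u_r\|$ and $\rho(t)=\|\dot u_r\|/\|u_r\|$ satisfy
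\begin{equation}\label{e:f}
f'=\frac{\langle u_r,\dot u_r\rangle}{\|u_r\|^2},\qquad f''=2\rho^2-2(f')^2\ge0.
\end{equation}

\subsection{The center manifold}
By \cite[Proposition 2.4]{DLHMSS}, a single center manifold $\Mcal\subset\Sigma$ of class $C^3$ contains all flat singular points near a given one. What follows holds at each of them.

Let $\Phi$ parametrize $\Mcal$ as a graph over $T_z\Mcal$. Let $\mathbf n$ be a unit normal of $\Mcal$ in $\Sigma$, and let $\mathbf p$ be the nearest point projection onto $\Mcal$. Define the $C^2$ chart $\Psi(x,t)$ of $\Sigma$ by $\mathbf p(\Psi)=\Phi(x)$ and $(\Psi-\Phi)\cdot\mathbf n=t$. Graphs over $\Mcal$ are taken in this chart. Recording each sheet of $N$ by its coordinate $t$, we write $N=(\eta,U)$ with $U$ valued in $Y$. We let $\mathbf T_F$ be the current carried by the graph of $N$, and set $D(r)=\int_{B_r}|\nabla N|^2$.

\begin{itemize}
\item[(N1)] There is an integer $k\ge2$ such that every sequence $r_j\downarrow0$ has a subsequence along which $N_{r_j}/\|N_{r_j}\|$ converges in $W^{1,2}_{\rm loc}(\R^m)$ to a nonzero $k$-homogeneous minimizer. In particular the limit has zero average.
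\item[(N2)] $N(0)=Q\llbracket0\rrbracket$, and there is $\gamma\in(0,1)$ such that, for small $r$,
\[
\operatorname{Lip}(N|_{B_r})\le Cr^\gamma,\qquad \|T-\mathbf T_F\|_q\big(\mathbf p^{-1}(\Phi(B_r))\big)+\int_{B_r}|\eta|\le Cr^\gamma D(4r).
\]
\end{itemize}
Statement (N1) is \cite[Proposition 2.8]{DLHMSS}. It is stated there on the unit ball and with another normalization; the form above follows by rescaling, since the limits are nonzero and homogeneous. Statement (N2) consists of the estimates of \cite[Theorem 17.24]{DLHMS}, summed over Whitney regions by \cite[Lemma 4.5]{DLS}. This summation is allowed at every small radius by \cite[Proposition 2.4]{DLHMSS}; compare \cite[Section 3]{Sk} and \cite[Section 5]{SSS}. By (N1), for small $r$,
\begin{equation}\label{e:doubling}
\int_{B_r}|N|^2+r^2D(4r)\le C\int_{B_r}|U|^2.
\end{equation}

\section{Almost Dir-minimality of the average-free part}\label{s:almost}

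The comparison below follows \cite[Section 5]{SSS}. We use a competitor with the same average as $N$, so that the first-order terms cancel.

\begin{proposition}\label{p:almost}
For small $r$, the minimizer $u$ in $B_r$ with the trace of $U$ satisfies
\[
\int_{B_r}|U-u|^2\le Cr^\gamma\int_{B_r}|U|^2.
\]
\end{proposition}

\begin{proof}
The vector $\Psi-\Phi=t\mathbf n+O(t^2)$ is normal to $\Mcal$, and its $x$-derivatives are $O(t)$. In the chart $\Psi$ the metric therefore satisfies
\[
g_{ij}=g_{ij}(x,0)+tb_{ij}(x)+O(t^2),\qquad g_{it}=O(t),\qquad g_{tt}=1+O(t).
\]
The square of the area integrand $\mathcal A(x,t,\zeta)$ of a graph is a quadratic polynomial in the slope $\zeta$. For $|x|+|t|\le Cr$ it equals
\[
\big(a(x)+b(x)t+O(t^2)\big)^2+O(|t||\zeta|)+(1+O(r))|\zeta|^2,
\]
where $a=1+O(r)$ and $b$ is bounded. Consequently, for all $\zeta$,
\begin{equation}\label{e:area}
-C\big(|\zeta|^4+r|\zeta|^2+t^2/r\big)\le\mathcal A-a-bt-\tfrac12|\zeta|^2\le C\big(r|\zeta|^2+t^2/r\big).
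\end{equation}

Put $H=r^{-2}\int_{B_r}|U|^2$. By the maximum principle, $|u|\le Cr$. By Lipschitz truncation followed by retraction, there is a Lipschitz map $\tilde u:B_r\to Y$ with the trace of $U$, with $|\tilde u|\le Cr$, and with $\int|\nabla\tilde u|^2\le\int|\nabla u|^2+rH$. Poincar\'e's inequality and \eqref{e:doubling} give $\int_{B_r}|\tilde u|^2\le Cr^2H$.

The graphs of $(\eta,\tilde u)$ and $(\eta,U)$ over $B_r$ have the same boundary mod$(q)$, and they lie in a small ball of $\Sigma$. We may thus add their difference to $T$. The mass mod$(q)$ of $\mathbf T_F$ is its area counted with multiplicity, because over each point its $Q$ sheets have the same orientation. Minimality and (N2) then show that the area of the graph of $(\eta,U)$ exceeds that of $(\eta,\tilde u)$ by at most $Cr^\gamma H$.

Now sum \eqref{e:area} over the sheets. The terms $Q(a+b\eta+\frac12|\nabla\eta|^2)$ are the same for both graphs. Using (N2) and \eqref{e:doubling} for the errors, we get
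\[
\int_{B_r}|\nabla U|^2\le\int_{B_r}|\nabla u|^2+Cr^\gamma H.
\]
The claim follows from (D4) and Poincar\'e's inequality for $d_Y(U,u)\in W_0^{1,2}(B_r)$.
\end{proof}

\section{Decay of the rescalings and proof of the main results}\label{s:decay}

Our key estimate improves the Cauchy--Schwarz inequality $|\langle u,\dot u\rangle|\le\|u\|\|\dot u\|$ for minimizers that are nearly homogeneous.

\begin{theorem}\label{t:loj}
There are $\rho_0,c_0>0$, depending only on $m,Q,k$, such that every minimizer $u$ in $B_1$ with $\|u\|=1$ and $\rho:=\|\dot u\|\le\rho_0$ satisfies
\begin{equation}\label{e:loj}
|\langle u,\dot u\rangle|\le\Lambda(\rho):=\rho\exp\big(-c_0\sqrt{\log(1/\rho)}\big).
\end{equation}
If $p\in\Pcal_k$ has no critical points in $\R^m\setminus\{0\}$, and $\rho+\|h-p\|$ is small enough depending on $p$, then $|\langle u,\dot u\rangle|\le C(p)\rho^2$.
\end{theorem}

We prove Theorem \ref{t:loj} in Section \ref{s:loj}. Here we derive its consequences. We may assume that $\Lambda(\rho)\le\rho/2$ on $[0,\rho_0]$, so that \eqref{e:f} gives
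\begin{equation}\label{e:ode}
f''\ge\rho^2\quad\text{and}\quad|f'|\le\Lambda(\rho)\qquad\text{wherever }\rho(t)\le\rho_0.
\end{equation}

\begin{lemma}\label{l:seq}
Suppose that $\sigma_n\ge0$ and that $S_n:=\sum_{j\ge n}\sigma_j^2\le\min\{\frac12,C_0\Lambda(\sigma_n)\}$ for all $n\ge1$. Then
\[
S_n\le C/n,\qquad \sum_{j\ge n}\sigma_j\le C\exp\big(-c\sqrt{\log(1/S_n)}\big),
\]
where $c$ depends only on $c_0$, and $C$ only on $c_0$ and $C_0$.
\end{lemma}

\begin{proof}
Consider the indices $n$ with $2^{-l-1}<S_n\le2^{-l}$. For these, $\sigma_n^2\le2^{-l}$, so the hypothesis gives $\sigma_n\ge C^{-1}2^{-l}\exp(c\sqrt l)$. The sum of their squares is at most $2^{-l}$. Hence there are at most $C2^l$ such indices, and the corresponding $\sigma_n$ sum to at most $C\exp(-c\sqrt l)$. Now sum over $l$ and decrease $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $r_n=2^{-n}$. By Proposition \ref{p:almost} and (N1), for large $n$ there is a minimizer $u^n$ in $B_4$ whose distance in $L^2(B_4)$ from $U_{r_n}/\|U_{r_n}\|$ is at most $\eps_n:=C2^{-\gamma n/2}$. Let $f_n$ and $\rho_n$ be the functions in \eqref{e:f} associated with $u^n$, and put $t_0=\log2$. By (N1) and (D2), $f_n\to0$ and $\rho_n\to0$ uniformly on $[-t_0,t_0]$. Since $\|\dot u^n\|_{L^2(B_r)}$ increases with $r$, we have $\rho_n(t)\le C\rho_n(t')$ for $t\le t'$ in this interval.

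Set $\mu_n=\log(\|U_{r_{n-1}}\|/\|U_{r_n}\|)$, which tends to zero. Up to errors $O(\eps_n)$, we have $\mu_n=f_n(t_0)-f_n(0)$ and $\mu_{n+1}=f_n(0)-f_n(-t_0)$. Thus \eqref{e:ode} yields
\begin{equation}\label{e:mu}
\mu_n-\mu_{n+1}\ge c\rho_n(0)^2-C\eps_n,\qquad |\mu_{n+1}|\le C\Lambda(\rho_n(0))+C\eps_n.
\end{equation}
Put $\sigma_n=\rho_n(0)+\eps_n^{1/2}$. Summing the first inequality from $n+1$ onwards and using the second, we find
\[
S_n\le\sigma_n^2+C\mu_{n+1}+C\eps_n\le C\Lambda(\sigma_n).
\]
After a shift of the index, Lemma \ref{l:seq} gives $\sum_{j\ge n}\sigma_j\le C\exp(-c\sqrt{\log n})$.

Integrating $r\partial_ru^n_r=\dot u^n_r$ over $[\frac12,1]$ shows that
\[
\|U_{r_{n+1}}-U_{r_n}\|\le C\sigma_n\|U_{r_n}\|.
\]
Since $\sum\sigma_n<\infty$, the maps $U_{r_n}$ converge in $L^2(B_1)$ to a nonzero limit $v$. By (N1) and (D3), $v$ has the form stated in the theorem. Its homogeneity lets us pass to intermediate radii, so $\|U_r-v\|\le C\varpi(r)$.

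If $p$ has no critical points away from the origin, we can now use the second part of Theorem \ref{t:loj} in \eqref{e:mu}. This gives $S_n\le C\sigma_n^2=C(S_n-S_{n+1})$. Hence $S_n$ decays geometrically, and $\|U_r-v\|\le Cr^\alpha$.

By \eqref{e:doubling} we now have $D(r)\le Cr^{m+2k-2}$. So $\eta_r$ is bounded in $W^{1,2}(B_1)$, while (N2) gives $\|\eta_r\|_{L^1(B_1)}\le Cr^{k-2+\gamma}\le Cr^\gamma$. By interpolation, $\|\eta_r\|\le Cr^\alpha$ for some $\alpha>0$. This bounds the first term in \eqref{e:main}, and also the part of the second term carried by the graph of $N$. By (N2), the rest of $T$ in $\mathbf B_r(z)$ has mass at most $Cr^{m+2k-2+\gamma}$. It lies within distance $r$ of $z\in\mathbf G$, so it contributes at most $Cr^{m+2k+\gamma}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:strata}]
We use Whitney's extension theorem as in \cite{GP}. Fix one chart of $\Mcal$, and let $h$ be the signed norm of $U$ in this chart. For integers $k\ge2$ and $l\geq 3$, consider the points $y$ for which there is a homogeneous polynomial $p_y$ of degree $k$ with $\|p_y\|\le l$ and
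\[
\fint_{B_r(y)}|h-p_y(\cdot-y)|^2\le l\,r^{2k}\varpi(r)^2\qquad\text{for }r\le1/l.
\]
They form a closed set $S_{k,l}$. By Theorem \ref{t:main}, each flat singular point lies in some $S_{k,l}$, with $p_y$ equal to its polynomial up to a linear change of variables.

For $y,y'\in S_{k,l}$, compare the two expansions in $B_{|y-y'|}(y)$. By the equivalence of norms on polynomials, the derivatives of order $i\le k$ of $p_y(\cdot-y)-p_{y'}(\cdot-y')$ at $y$ are $o(|y-y'|^{k-i})$, uniformly. Whitney's theorem gives a function $F\in C^k$ with these Taylor polynomials.

The $C^1$ map $\nabla^{k-1}F$ vanishes on $S_{k,l}$. The kernel of its differential at $y$ is the invariant subspace of $p_y$. If this subspace has dimension $j$, the implicit function theorem places $S_{k,l}$, near $y$, in a $C^1$ submanifold of dimension $j$. Finally $j\le m-2$, because a nonzero homogeneous harmonic polynomial of degree $k\geq 2$ cannot depend on only one variable.
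\end{proof}

\section{Variational estimates}\label{s:var}

In Sections \ref{s:var}--\ref{s:loj}, $u$ is a minimizer in $B_4$ and $P\in\Pcal_k\setminus\{0\}$. Constants depend only on $m,Q,k$ and on a bound for $\|u\|_{L^2(B_4)}+\|P\|$. In particular $|\nabla u|\le C$ in $B_3$. We set
\begin{gather*}
w=h-P,\qquad A=\nabla w\otimes\nabla w+h^2\nabla\omega^T\nabla\omega,\qquad e=\operatorname{tr}A=|\nabla w|^2+h^2V,\\
E=\int_{B_3}(e+w^2),\qquad \rho=\|\dot u\|_{L^2(B_4)},\qquad d=\dist(\cdot,\{P=0\}).
\end{gather*}
Note that $|\dot u|^2=\dot w^2+h^2|x\cdot\nabla\omega|^2$. Since $P\in\Pcal_k$, an integration by parts gives
\begin{equation}\label{e:We}
W(r)=r^{2-m-2k}\int_{B_r}e-kr^{1-m-2k}\int_{\partial B_r}w^2.
\end{equation}
Since $P$ has one sign in $B_{d(x)}(x)$, Harnack's inequality gives $|\nabla^jP|\le C|P|d^{-j}$. We also have $|P|\le Cd$ in $B_3$. Throughout, $\chi\in C_c^\infty(B_2;[0,1])$ is a radial function which is constant near the origin.

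\begin{lemma}\label{l:id}
We have $\nu\in L^1_{\rm loc}$ and $\Delta h=\Delta w=\nu$. If $X\in W^{1,s}$, $s>m$, has compact support and $R\in\Pcal_k$, then
\begin{gather}
\int\nu\,X\cdot\nabla P=\int A:\nabla X-\tfrac12e\dv X,\label{e:inner}\\
\Big|\int\chi R\,\nu\Big|\le C\|R\|\rho.\label{e:orth}
\end{gather}
If $G$ is odd and of class $C^1$, then
\begin{equation}\label{e:outer}
\int\chi G(P)\nu=\int\chi\Big(\frac{G(P)-G(-w)}{P+w}\,h^2V+G'(w)|\nabla w|^2\Big)+\int G(w)\nabla w\cdot\nabla\chi.
\end{equation}
\end{lemma}

\begin{proof}
In $\{u\ne0\}$, the equation $\Delta(h\omega)=0$ splits into
\begin{equation}\label{e:omega}
\Delta h=hV,\qquad \dv(h^2\nabla\omega)=-h^2V\omega.
\end{equation}
Let $\theta_\eps=\min\{1,(|h|/\eps-1)^+\}$. Testing $\Delta|h|=|\nu|$ with $\phi\theta_\eps$, where $\phi\ge0$ is a cutoff, gives $\int\phi\theta_\eps|\nu|\le\int|\nabla\phi||\nabla h|$. So $\nu\in L^1_{\rm loc}$.

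At a point of the interface in (D1), the one-sided gradients of $u$ have the form $a^\pm\otimes n$, where $n$ is the unit normal pointing into $\{h>0\}$. The one-sided limits of $\nabla h$ are $|a^\pm|n$, and they agree by (D1). Hence $\Delta h=\nu$ across the interface. The remaining set is $\mathcal H^{m-1}$-null, and it is removable because $h$ is Lipschitz.

For \eqref{e:inner} we may assume that $X$ is smooth. We have
\[
\nabla u^T\nabla u=A+\nabla P\otimes\nabla P+\nabla P\otimes\nabla w+\nabla w\otimes\nabla P.
\]
Insert this in the inner variation of (D2). The term quadratic in $P$ contributes zero. After an integration by parts, the mixed terms contribute $-\int\Delta w\,X\cdot\nabla P$. This proves \eqref{e:inner}.

Green's formula gives $\int\chi R\Delta h=-\int\chi'(|x|)|x|^{-1}R\dot h$, which implies \eqref{e:orth}. For \eqref{e:outer}, write $G(P)=(G(P)-G(-w))-G(w)$. Use $\nu=hV$ and $h=P+w$ in the first term, and $\nu=\Delta w$ in the second.
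\end{proof}

\begin{lemma}\label{l:harm}
Consider a sequence of pairs $(u_j,P_j)$ with $P_j\to p\ne0$. Suppose that $\int_B(e_j+w_j^2)\le C\delta_j^2$ in a ball $B\subset B_4$, where $\delta_j\to0$. Then every weak limit of $w_j/\delta_j$ in $W^{1,2}(B)$ is harmonic.
\end{lemma}

\begin{proof}
For $\phi\in C_c^\infty(B\setminus\{\nabla p=0\})$, take $X=\phi\nabla P_j/|\nabla P_j|^2$ in \eqref{e:inner}. This gives $\int\phi\Delta w_j=O(\delta_j^2)$. So the limit is harmonic outside the critical set of $p$. That set is algebraic of dimension at most $m-2$, and thus has zero capacity.
\end{proof}

\begin{lemma}\label{l:cpt}
Suppose that $\|u_j\|_{L^2(B_4)}$ is bounded and bounded away from zero, and that $\rho_j\to0$. Let $P_j$ be the $L^2(B_3)$-projection of $h_j$ onto $\Pcal_k$. Then, along a subsequence, $P_j\to p\ne0$, $w_j\to0$ uniformly in $B_3$, and $E_j\to0$. If moreover $\rho_j^2=o(E_j)$, then for each $r\in(0,3]$,
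\[
\int_{B_3}w_j^2+\int_{\partial B_r}w_j^2=o(E_j),\qquad \int_{B_r}e_j=(r/3)^{m+2k-2}E_j+o(E_j).
\]
\end{lemma}

\begin{proof}
We have $\|u_j-(u_j)_{1/2}\|_{L^2(B_4)}\le C\rho_j$. So $u_j$ subconverges to a nonzero $k$-homogeneous minimizer $pc$. The first claims follow from (D2) and \eqref{e:We}.

Suppose that $\rho_j^2=o(E_j)$. Any weak limit of $w_j/\sqrt{E_j}$ is then $k$-homogeneous, orthogonal to $\Pcal_k$, and harmonic by Lemma \ref{l:harm}. Hence it vanishes. The first estimate follows from the compactness of the Sobolev and trace embeddings. The second follows from \eqref{e:We}, since $W_j(3)-W_j(r)=O(\rho_j^2)$ by \eqref{e:weiss}.
\end{proof}

\begin{lemma}\label{l:bulk}
There is $\theta>0$ such that, if $x\in B_2$, $h(x)\ne0$ and $B=B_{\theta|h(x)|}(x)$, then $\sup_Be\le C\fint_{2B}e$. Moreover, for $\delta\in(0,1)$,
\begin{gather}
\int_{B_2}e\log^+(|h|/d)\le CE,\label{e:logd}\\
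\int_{\{|h|>\delta\}}\chi h^2V\le C\delta^{-2m}\sqrt E\,(E+\rho).\label{e:bulk}
\end{gather}
\end{lemma}

\begin{proof}
For small $\theta$ we have $2B\subset B_3$ and $|h|\ge|h(x)|/2$ in $2B$. Let $I=\fint_{2B}e$ and $\bar\omega=\fint_{2B}\omega$. By Poincar\'e's inequality, $\fint_{2B}|\omega-\bar\omega|^2\le CI$. The harmonic map $u-P\bar\omega$ has gradient
\[
(\omega\otimes\nabla w+h\nabla\omega)+(\omega-\bar\omega)\otimes\nabla P,
\]
and the first bracket has norm $\sqrt e$. This gradient is therefore bounded by $C\sqrt I$ in $B$. It follows that
\[
\sup_B\sqrt e\le C\sqrt I+C\sup_B|\omega-\bar\omega|\le C\sqrt I+C\theta\sup_B\sqrt e,
\]
and we absorb the last term.

Let $r$ be the radius of $B$. At points of $B$ where $d\le r$ we have $|P|\le C(d/r)\sup_B|P|$. Also $\fint_B\log(\sup_B|P|/|P|)\le C$ for all nonzero polynomials of degree at most $k$. Hence $\fint_B\log^+(|h|/d)\le C$. Cover $B_2\cap\{h\ne0\}$ by such balls, with doubles of bounded overlap. Summing over them gives \eqref{e:logd}.

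Next, cover $B_2\cap\{|h|>\delta\}$ by $C\delta^{-m}$ balls of radius $\theta\delta$ centered in this set. On each of them $\omega$ oscillates by at most $C\delta^{-m/2}\sqrt E$. So the values of a component $\omega_i$ on this set lie in a finite union $J$ of open intervals, with $|J|\le C\delta^{-2m}\sqrt E$. Put $F(t)=|J\cap(-\infty,t)|$, and test the second equation in \eqref{e:omega} with $\chi F(\omega_i)\theta_\eps$. The term containing $\nabla\theta_\eps$ is at most $C|\{\eps<|h|<2\eps\}\cap B_2|$, which tends to zero with $\eps$. Since $\chi$ is radial, $|h^2\nabla\omega\cdot\nabla\chi|\le C|\dot u|$. We obtain
\[
\int_{\{\omega_i\in J\}}\chi h^2|\nabla\omega_i|^2\le C|J|(E+\rho),
\]
and \eqref{e:bulk} follows by summing over $i$.
\end{proof}

\section{Choice of the test vector field}\label{s:field}

This section concerns only the polynomial $P$. For a scalar or vector $y$, put $\ell(y)=y\log(1/|y|)$ and $\ell(0)=0$. Let
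\[
\Ccal=\{P\ne0\}\cap\{d\,|\nabla P|\le|P|/2\}.
\]

\begin{proposition}\label{p:field}
For every $K\ge1$ there are $R\in\Pcal_k$, a field $X\in\bigcap_{s<\infty}W^{1,s}(B_2;\R^m)$ and a Lipschitz function $g$ on $B_2$ such that
\begin{equation}\label{e:field}
R+X\cdot\nabla P=\ell(P)+g
\end{equation}
and the following hold, with $C$ independent of $K$.
\begin{itemize}
\item[(i)] $\|R\|\le CK\exp(-K)$ and $|X|\le CK$.
\item[(ii)] Almost everywhere, $\nabla X$ is within $CK$ of a symmetric matrix with eigenvalues in $[0,\log^+(1/d)]$.
\item[(iii)] $|g|\le CK|P|$, $|\nabla g|\le CK|P|/d$, and $g=0$ outside $\Ccal$.
\end{itemize}
\end{proposition}

We first solve the problem on finite sets. We then interpolate, using the following finiteness principle.

\begin{theorem}[Fefferman--Shvartsman \cite{FS}]\label{t:FS}
There is $\gamma_m\ge1$ with the following property. Let $F$ assign a nonempty compact convex subset of $\R^m$ to each point of a metric space. If the restriction of $F$ to each set of at most $2^m$ points has a $1$-Lipschitz selection, then $F$ has a $\gamma_m$-Lipschitz selection.
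\end{theorem}

\subsection{Finite sets}

\begin{lemma}\label{l:res}
Given polynomials $f_1,\dots,f_l$ on $\R^n$ and a compact set, there is $C$ with the following property. For each $a$ in that set and each $K\ge1$, there is $\xi\in\R^n$ such that
\[
|\xi|\le CK\exp(-K),\qquad |\xi\cdot\nabla f_i(a)-\ell(f_i(a))|\le CK|f_i(a)|\quad\text{for all }i.
\]
\end{lemma}

\begin{proof}
Discard the $f_i$ which vanish identically. By Hironaka's resolution of singularities, in the form of \cite[Section 4]{BM}, there is a proper surjective analytic map $\pi$ from a manifold onto $\R^n$ such that each $f_i\circ\pi$ is locally a monomial times a nonvanishing function. The preimage of the compact set is covered by finitely many compact coordinate cubes of this kind.

Write $a=\pi(y)$ in one of them. Let $\xi$ be the image under $d\pi$ of
\[
\sum_{j:\,|y_j|\le\exp(-K)}\ell(y_j)\,\partial_j.
\]
The bound on $|\xi|$ holds because $\ell$ increases on $[0,\exp(-1)]$. Suppose that the monomial of $f_i\circ\pi$ is $y^\alpha$. If $f_i(a)\ne0$, then
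\[
\frac{\xi\cdot\nabla f_i(a)}{f_i(a)}=\sum_{|y_j|\le\exp(-K)}\alpha_j\log\frac1{|y_j|}+O(1)=\log\frac1{|f_i(a)|}+O(K).
\]
If $f_i(a)=0$, then $y_j=0$ for some $j$ with $\alpha_j>0$. Our vector is tangent to $\{y_j=0\}$, so $\xi\cdot\nabla f_i(a)=0$.
\end{proof}

Let $\mathbb B=\overline B_3$. A \emph{lift} of $R\in\Pcal_k$ on a finite set $S\subset\mathbb B$ is a map $\xi:S\to\R^m$ such that, for all $x,x'\in S$,
\begin{equation}\label{e:lift}
\begin{gathered}
|\xi(x)|\le C_1K,\qquad |\xi(x)-\xi(x')-\ell(x-x')|\le C_1K|x-x'|,\\
|R(x)+\xi(x)\cdot\nabla P(x)-\ell(P(x))|\le C_1K|P(x)|.
\end{gathered}
\end{equation}

\begin{lemma}\label{l:helly}
For each integer $N_0$ there is $C_1$, independent of $K$, such that some $R\in\Pcal_k$ with $\|R\|\le C_1K\exp(-K)$ has a lift on every set of at most $2N_0$ points.
\end{lemma}

\begin{proof}
Let $N_1=2N_0(1+\dim\Pcal_k)$. Regard $P(x_i)$ and the coordinates of $x_i-x_j$ as polynomials in the variables $(P,x_1,\dots,x_{N_1})\in\Pcal_k\times(\R^m)^{N_1}$, and apply Lemma \ref{l:res} to them. We have $|y_l|\log(|y|/|y_l|)\le|y|$ for each coordinate $y_l$ of a vector $y$. Hence, for every set $S$ of at most $N_1$ points, some $R$ with $\|R\|\le C_1K\exp(-K)$ has a lift on $S$.

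The polynomials with this property form a compact convex set $\mathcal R(S)$, which shrinks as $S$ grows. So any $1+\dim\Pcal_k$ of the sets $\mathcal R(S)$ with $\#S\le2N_0$ have a common point. By Helly's theorem, all of them do.
\end{proof}

\subsection{Admissible fields}
Let
\[
\mathcal G(x)=\{\zeta\in\R^m:|\zeta|\le1,\ |\zeta\cdot\nabla P(x)|\le|P(x)|\}.
\]
Call a field \emph{admissible} if it is a $1$-Lipschitz selection of $\mathcal G$ on $\mathbb B$. Let $\Ecal(x)$ be the set of values of admissible fields at $x$. It is compact, convex and symmetric, and
\begin{equation}\label{e:E}
\overline B_{cd(x)}\subset\Ecal(x)\subset\Ecal(x')+\overline B_{|x-x'|}.
\end{equation}
The first inclusion holds because $c\,d(\cdot)\,\zeta$ is admissible for every $\zeta\in\overline B_1$. Put $\mathbb B^*=\mathbb B\setminus\{P=0\}$.

\begin{lemma}\label{l:rough}
There are $R\in\Pcal_k$ with $\|R\|\le CK\exp(-K)$ and a map $\xi:\mathbb B^*\to\R^m$ which satisfy the first and third inequalities in \eqref{e:lift} and
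\begin{equation}\label{e:two}
\xi(x)-\xi(x')-\ell(x-x')\in CK\big(\Ecal(x)+\overline B_{|x-x'|}\big).
\end{equation}
\end{lemma}

\begin{proof}
Fix $x\in\mathbb B^*$. We claim that there is a set $S(x)\ni x$ of at most $N_0:=m2^m+1$ points such that every $1$-Lipschitz selection of $\mathcal G$ on $S(x)$ takes at $x$ a value in $C\Ecal(x)$.

By John's theorem there are linear functionals $\lambda_1,\dots,\lambda_m$ with
\[
\Ecal(x)\subset\{\max_i|\lambda_i|\le1\}\subset m\,\Ecal(x).
\]
Fix $i$, and modify $\mathcal G$ at the single point $x$ by intersecting $\mathcal G(x)$ with $\{\lambda_i\ge2\gamma_m\}$. The modified map has no $\gamma_m$-Lipschitz selection: dividing one by $\gamma_m$ would give an admissible field with $\lambda_i\ge2$ at $x$. By Theorem \ref{t:FS}, the modified map has no $1$-Lipschitz selection on some set $S_i$ of at most $2^m$ points. (If the modified value is empty, take $S_i=\{x\}$.) By symmetry, every $1$-Lipschitz selection of $\mathcal G$ on $S_i\cup\{x\}$ has $|\lambda_i|<2\gamma_m$ at $x$. So $S(x)=\{x\}\cup\bigcup_iS_i$ is as claimed.

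Take $R$ from Lemma \ref{l:helly}. Let $\xi(x)$ be the value at $x$ of some lift of $R$ on $S(x)$. Given $x$ and $x'$, let $\tilde\xi$ be a lift on $S(x)\cup S(x')$. The difference of two lifts, divided by $2C_1K$, is a $1$-Lipschitz selection of $\mathcal G$. Hence $\xi(x)-\tilde\xi(x)\in CK\Ecal(x)$, and likewise at $x'$. Now \eqref{e:two} follows from \eqref{e:lift} for $\tilde\xi$ and from \eqref{e:E}.
\end{proof}

\begin{lemma}\label{l:Gamma}
There is a Lipschitz field $\Gamma$ of nonnegative symmetric matrices on $\mathbb B$ such that
\[
C^{-1}\Gamma^{1/2}\overline B_1\subset\Ecal\subset C\,\Gamma^{1/2}\overline B_1\qquad\text{on }\mathbb B^*
\]
and, almost everywhere and for all vectors $a,b$,
\begin{equation}\label{e:dGamma}
|a\cdot(\partial_l\Gamma)b|\le C\big(|\Gamma^{1/2}a||b|+|a||\Gamma^{1/2}b|\big).
\end{equation}
\end{lemma}

\begin{proof}
For $1\le j\le m$ set
\[
y_j(x)=\max_{\dim H=j}\ \min_{a\in H,\,|a|=1}\ \max_{\zeta\in\Ecal(x)}a\cdot\zeta.
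\]
This function is $1$-Lipschitz by \eqref{e:E}. For an ellipsoid it is the $j$-th largest semiaxis. By John's theorem, $\Ecal(x)$ therefore has volume at most $C\prod_jy_j(x)$, and it contains $j$ orthogonal vectors of length $y_j(x)/\sqrt m$.

For each $j$, cover $\mathbb B^*$ by balls $B$ with centers $x_B\in\mathbb B^*$ and radii $y_j(x_B)/(10m)$, whose doubles have bounded overlap. For each $B$, choose $j$ admissible fields whose values at $x_B$ are such orthogonal vectors. Multiply them by a standard cutoff which equals $1$ on $B$ and vanishes outside $2B$. The resulting fields $Z$ are $C$-Lipschitz and take values in $\Ecal$. At each point, boundedly many of them are nonzero.

Let $\Gamma=\sum Z\otimes Z$, where the sum runs over all these fields. Then \eqref{e:dGamma} and the first inclusion hold. On $B$, the matrix formed by its $j$ fields has all singular values at least $cy_j$. So the $j$-th largest eigenvalue of $\Gamma^{1/2}$ is at least $cy_j$ on $\mathbb B^*$. Thus the convex body $\Ecal$ contains an ellipsoid $C^{-1}\Gamma^{1/2}\overline B_1$ of comparable volume. This gives the second inclusion.
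\end{proof}

\subsection{Construction of the field}

\begin{proof}[Proof of Proposition \ref{p:field}]
Take $R$, $\xi$ and $\Gamma$ from the last two lemmas. The idea is to smooth the component of $\xi$ along each axis of $\Ecal$ at the scale of that axis.

\emph{Step 1: smoothing at a fixed scale.} For $t\in2^{\mathbb Z}$ with $t\ge1$, set $\xi_t=0$. For $t\in2^{\mathbb Z}$ with $t<1$, choose a maximal $t$-separated subset of $\mathbb B^*$. Choose a partition of unity $\{\phi_y\}$ on $\mathbb B$, subordinate to the balls $B_{2t}(y)$ centered in this subset, with $|\nabla\phi_y|\le C/t$. Set
\[
\xi_t(x)=\sum_y\phi_y(x)\big(\xi(y)+(x-y)\log(1/t)\big).
\]
For $x\in\mathbb B^*\cap B_{2t}(y)$, \eqref{e:two} shows that the bracket differs from $\xi(x)$ by an element of $CK(\Ecal(x)+\overline B_t)$.

Fix $\eps\in(0,1)$ and put $\Gamma_\eps=\Gamma+\eps^2I$. At a given point $x\in\mathbb B^*$, use an orthonormal eigenbasis of $\Gamma_\eps(x)$, with eigenvalues $\lambda_i^2\le C$. Since $\sum_y\nabla\phi_y=0$, we get for all $t$
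\begin{equation}\label{e:xit}
|(\xi_t-\xi)_i|\le CK(\lambda_i+t),\qquad |\partial_l(\xi_t)_i-\delta_{il}\log^+(1/t)|\le CK\,\frac{\lambda_i+t}t.
\end{equation}

\emph{Step 2: summing over scales.} Fix $\varphi\in C_c^\infty((\frac14,4))$ with $\sum_{t\in2^{\mathbb Z}}\varphi(s/t^2)=1$ for $s>0$. Define
\[
X_\eps=\sum_{t\in2^{\mathbb Z}}\varphi(\Gamma_\eps/t^2)\,\xi_t.
\]
The sum is finite, so $X_\eps$ is Lipschitz on $\mathbb B$. Only scales $t\in(\lambda_i/2,2\lambda_i)$ contribute to its $i$-th component at $x$. Hence $|(X_\eps-\xi)_i|\le CK\lambda_i$.

The derivative of a function of a symmetric matrix is given, in an eigenbasis, by divided differences. Using also $\sum_t\varphi(\Gamma_\eps/t^2)=I$, we obtain at almost every $x$
\[
\partial_l(X_\eps)_i=\sum_t\varphi(\lambda_i^2/t^2)\,\partial_l(\xi_t)_i+\sum_t\sum_j\frac{\varphi(\lambda_i^2/t^2)-\varphi(\lambda_j^2/t^2)}{\lambda_i^2-\lambda_j^2}\,(\partial_l\Gamma)_{ij}\,(\xi_t-\xi)_j.
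\]
The quotient is read as a derivative when $\lambda_i=\lambda_j$. By \eqref{e:xit}, the first sum is $\delta_{il}\log(1/\lambda_i)+O(K)$.

In the second sum, fix $j$ and put $\lambda=\max\{\lambda_i,\lambda_j\}$. At most four values of $t$ contribute, and they satisfy $t\le2\lambda$. The three factors are bounded by $C\lambda^{-2}$, $C\lambda$ and $CK\lambda$, by the smoothness of $\varphi$, \eqref{e:dGamma} and \eqref{e:xit}. Thus $|\nabla X_\eps+\frac12\log\Gamma_\eps|\le CK$.

By \eqref{e:E} we have $cd\le\lambda_i\le C$, and $\log d\in L^s(B_3)$ for all $s<\infty$. Letting $\eps\to0$ gives a field $X_0\in\bigcap_sW^{1,s}(B_3)$ with
\begin{equation}\label{e:X0}
X_0-\xi\in CK\Ecal\ \text{ on }\mathbb B^*,\qquad |\nabla X_0-M|\le CK,\qquad M:=-\tfrac12\log\Gamma.
\end{equation}
The eigenvalues of $M$ lie in $[-C,\log(1/d)+C]$. So $X_0$ satisfies (i) and (ii). By \eqref{e:X0} and \eqref{e:lift}, the function $g_0:=R+X_0\cdot\nabla P-\ell(P)$ satisfies $|g_0|\le CK|P|$.

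\emph{Step 3: the gradient of $g_0$.} Let $x_0\in B_2\cap\mathbb B^*$ and $d_0=d(x_0)$, and put $B=B_{d_0/2}(x_0)\subset B_3$. By \eqref{e:E}, $C^{-1}\Gamma(x_0)\le\Gamma\le C\Gamma(x_0)$ in $B$. The logarithm is operator monotone, so $|M-M(x_0)|\le C$ in $B$. The affine field $\bar X(x)=X_0(x_0)+M(x_0)(x-x_0)$ therefore satisfies
\[
|X_0-\bar X|+d_0|\nabla(X_0-\bar X)|\le CKd_0\qquad\text{in }B.
\]
Now write
\[
g_0=\Big[R+\bar X\cdot\nabla P-P\log\frac1{|P(x_0)|}\Big]+\Big[(X_0-\bar X)\cdot\nabla P+P\log\frac{|P|}{|P(x_0)|}\Big].
\]
By Harnack's inequality, the second bracket is $O(K|P(x_0)|)$ in $B$, and its gradient is $O(K|P(x_0)|/d_0)$. The first bracket is then a polynomial of degree at most $k$ which is $O(K|P(x_0)|)$ in $B$. So it obeys the same gradient bound. Hence $|\nabla g_0|\le CK|P|/d$.

\emph{Step 4: removing the error outside $\Ccal$.} Fix a smooth function $\psi:\R\to[0,1]$ which vanishes on $(-\infty,\frac14]$ and equals $1$ on $[\frac12,\infty)$. On $\{P\ne0\}$ put $\beta=\psi(d|\nabla P|/|P|)$, so that $|\nabla\beta|\le C/d$. Set
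\[
X=X_0-\beta g_0\frac{\nabla P}{|\nabla P|^2},\qquad g=(1-\beta)g_0,
\]
and put $X=X_0$, $g=0$ on $\{P=0\}$. Where $\beta\ne0$, $|\nabla P|$ is comparable to $|P|/d$. So $X-X_0$ is bounded by $CKd$ and is $CK$-Lipschitz. Then \eqref{e:field} and (i)--(iii) hold.
\end{proof}

\section{Proof of the \L ojasiewicz inequality}\label{s:loj}

It remains to control the error $g$. For this we use that $\Ccal$ behaves like a set of codimension two.

\begin{lemma}\label{l:error}
Suppose that $0<E\le\frac12$, and let $L=\log(1/E)$. Then the function $g$ of Proposition \ref{p:field} satisfies
\[
\Big|\int\chi g\,\nu\Big|\le CK\sqrt L\,E.
\]
\end{lemma}

\begin{proof}
Let $\Ccal'=B_2\cap\Ccal\cap\{|P|\le4|w|\}$. We first show that
\begin{equation}\label{e:hardy}
\int_{\Ccal'}\frac{P^2}{d^2}\le CLE.
\end{equation}
For multi-indices with $|\alpha|\le k$, put $f_\alpha=d^{|\alpha|}\partial^\alpha P$. These functions are locally Lipschitz and semialgebraic of bounded complexity, and $|f_\alpha|\le C|P|$.

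Let $x\in\Ccal$ be a point where $d$ is differentiable. Put $b=\nabla d(x)$ and $\tilde P(y)=P(x+d(x)y)/P(x)$. For $a\in\R^m$,
\[
\partial_af_\alpha(x)=\frac{P(x)}{d(x)}\,\partial^\alpha\big[\partial_a\tilde P+(a\cdot b)\,y\cdot\nabla\tilde P\big](0).
\]
The polynomial $\tilde P$ is harmonic, positive in $B_1$, and vanishes at some point of $\partial B_1$. It satisfies $\tilde P(0)=1$ and $|\nabla\tilde P(0)|\le\frac12$. Polynomials of degree at most $k$ with these properties form a compact set, and none of them is affine.

If the bracket vanishes identically, its terms of top degree give $a\cdot b=0$, and then $\partial_a\tilde P=0$. A harmonic function of one variable is affine, so the bracket has rank at least two as a linear function of $a$. By compactness,
\[
\frac{P^2}{d^2}\le C\sum_{\alpha,\alpha'}\sum_{i<j}|\partial_if_\alpha\,\partial_jf_{\alpha'}-\partial_jf_\alpha\,\partial_if_{\alpha'}|\qquad\text{a.e. in }\Ccal.
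\]

Fix one term of this sum, and a $2$-plane $\Pi$ parallel to the $i$-th and $j$-th axes. Let $\mu=\sup_{\Pi\cap B_2}|w|$. The map $(f_\alpha,f_{\alpha'})$ sends $\Pi\cap\Ccal'$ into a disk of radius $C\mu$. Almost all of its fibers in $\Pi\cap B_2$ are finite. They then have at most $C(m,k)$ points, by the uniform bound on the number of components of semialgebraic sets \cite{BCR}. By the area formula, our term has integral at most $C\mu^2$ over $\Pi\cap\Ccal'$.

We bound $\mu$ as in the inequality of Brezis and Gallou\"et \cite{BG}. At a point of $\Pi\cap B_2$, the Lipschitz function $w$ is within $CE$ of its mean on the circle of radius $E$ in $\Pi$ around that point. This mean is within $C\sqrt L\,\|\nabla w\|_{L^2(\Pi\cap B_3)}$ of the means on the concentric circles with radii in $[\frac12,1]$. Hence
\[
\mu^2\le CL\int_{\Pi\cap B_3}(|\nabla w|^2+w^2)+CE^2.
\]
Integrating over $\Pi$ proves \eqref{e:hardy}.

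Now let $\beta'=\psi(|w|/|P|)$, with $\psi$ as in Step 4 above. Where $\beta'\ne1$ we have $|P|\le2|h|$, and so $|g\nu|\le CKh^2V$. Thus $|\int\chi(1-\beta')g\nu|\le CKE$. The function $\phi=\chi\beta'g$ is Lipschitz, and $|\nabla\phi|\le CK(|\nabla w|+|P|/d)\mathbf 1_{\Ccal'}$. By \eqref{e:hardy},
\[
\Big|\int\phi\nu\Big|=\Big|\int\nabla\phi\cdot\nabla w\Big|\le CK\sqrt L\,E.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:loj}]
We rescale to $B_4$ and normalize so that $\|u\|_{L^2(B_4)}=1$. It suffices to prove the estimates along a subsequence of any sequence with $\rho\to0$, provided that $c_0$ does not depend on the sequence. We drop the index and choose $P$ as in Lemma \ref{l:cpt}. By \eqref{e:weiss} and an integration by parts,
\[
(m+2k)\int_{B_4}u\cdot\dot u=4^{m+2k}W(4)-2\rho^2.
\]
Moreover $W(4)=W(3)+O(\rho^2)$, and $|W(3)|\le CE$ by \eqref{e:We}. Thus $|\int_{B_4}u\cdot\dot u|\le C(E+\rho^2)$, and it is enough to bound $E$.

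\emph{The general case.} If $E<\rho^{4/3}$ we are done. So assume that $E\ge\rho^{4/3}$ and $E>0$. Then all of Lemma \ref{l:cpt} applies, and $L=\log(1/E)\to\infty$. Let $\chi=1$ on $B_1$, and put $s=|P|+|w|$. Apply Proposition \ref{p:field}, with $K$ to be chosen. By \eqref{e:field} and \eqref{e:inner},
\begin{equation}\label{e:test}
\int\chi R\nu=\int\chi\ell(P)\nu+\int\Big(\tfrac12e\dv(\chi X)-A:\nabla(\chi X)\Big)+\int\chi g\nu.
\end{equation}

For the first term, use \eqref{e:outer} with $G(y)=y\log(1/(|y|+\eps))$ and let $\eps\to0$. We have $G'(y)\ge\log(1/(|y|+\eps))-1$. Also $|\ell(w)|\le L|w|+CLE$, so Lemma \ref{l:cpt} gives $\int_{B_2}|\ell(w)||\nabla w|=o(LE)$. Therefore
\[
\int\chi\ell(P)\nu\ge\mathcal I-o(LE),\qquad \mathcal I:=\int\chi\Big(|\nabla w|^2\log\frac1{|w|}+h^2V\log\frac1s\Big).
\]

For the second term, let $M\ge0$ be a symmetric matrix with largest eigenvalue $\lambda$. Since $A\ge0$ has trace $e$, we have $\frac12e\operatorname{tr}M-A:M\ge-\frac12\lambda e$. Since $s\le Cd+|h|$, we also have $\log^+(1/d)\le\log(1/s)+\log^+(|h|/d)+C$. By Proposition \ref{p:field}(i)--(ii) and \eqref{e:logd}, the second term in \eqref{e:test} is at least
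\[
-\frac12\int\chi e\log\frac1s-CKE\ge-\frac12\mathcal I-CKE.
\]

Next we bound $\mathcal I$ from below. Since $w$ is $C$-Lipschitz, $|w|\le CE^{1/(m+2)}$ in $B_2$. Let $\delta=E^{1/(16m)}$. On $B_2\cap\{|h|\le\delta\}$ we have $s\le C\delta$. By \eqref{e:bulk} and $\rho\le E^{3/4}$, we have $\int_{\{|h|>\delta\}}\chi h^2V\le CE^{9/8}$. Together with Lemma \ref{l:cpt}, these give
\[
\mathcal I\ge cL\int_{B_1}e-o(LE)\ge c'LE.
\]

Insert these bounds, Lemma \ref{l:error} and \eqref{e:orth} in \eqref{e:test}. We obtain constants $c_2,C_2>0$, depending only on $m,Q,k$, such that eventually
\[
c_2LE\le C_2K\sqrt L\,E+C_2K\exp(-K)\rho.
\]
Choose $K=c_2\sqrt L/(2C_2)$. Then $E\le\rho\exp(-c\sqrt L)$. In particular $E\le\rho$, so $L\ge\log(1/\rho)$. This proves \eqref{e:loj}.

\emph{The case without critical points.} Suppose that $P$ converges to a polynomial with no critical points away from the origin. Suppose, for a contradiction, that $\rho^2=o(E)$. Let $\chi$ vanish on $B_{1/2}$ and equal $1$ on $B_{3/2}\setminus B_1$. Fix a small $\delta>0$, and put
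\[
G(y)=\delta\tanh(y/\delta),\qquad X=\chi G(P)\frac{\nabla P}{|\nabla P|^2}.
\]
Then $\nabla X=\chi G'(P)\,n\otimes n+O(\delta)$, where $n=\nabla P/|\nabla P|$. So \eqref{e:inner} gives
\[
\int\chi G(P)\nu\le\frac12\int\chi G'(P)e+C\delta E.
\]
On the other hand, $w\to0$ uniformly, $G(y)/y\ge G'(y)$ and $G'(0)=1$. So \eqref{e:outer} and Lemma \ref{l:cpt} give
\[
\int\chi G(P)\nu\ge\int\chi\big(G'(P)h^2V+|\nabla w|^2\big)-o(E).
\]
We have $G'\le1$ everywhere, and eventually $G'(P)\ge c$ on $\{|h|\le\delta\}$. By \eqref{e:bulk}, $\int_{\{|h|>\delta\}}\chi h^2V=o(E)$. Hence $\int\chi e\le C\delta E+o(E)$, with $C$ independent of $\delta$. For small $\delta$ this contradicts Lemma \ref{l:cpt}. Thus $E\le C\rho^2$.
\end{proof}

\section{Failure of the power rate}\label{s:slow}

Slow convergence caused by non-integrable deformations goes back to Adams and Simon \cite{AS}. In our example, the non-integrable deformation joins two nodal domains that carry different vectors $c$.

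In this section $k=2$, and $P[r]$ denotes the $L^2(B_1)$-projection of $h_r$ onto $\Pcal_2$. If a minimizer in $B_4$ has frequency $2$ at the origin, then $W\ge0$, and \eqref{e:weiss} gives
\begin{equation}\label{e:HS}
2\int_{B_4}|\dot u|^2|x|^{-m-4}\le W(4).
\end{equation}

\begin{lemma}\label{l:lin}
Let $u_j$ be minimizers in $B_4$ with frequency $2$ at the origin and $0<W_j(4)\to0$. Suppose that $u_j\to pc$ in $L^2(B_4)$, where the quadratic form $p$ has rank two. Then, for $0<r'<r\le1$,
\[
W_j(r)-W_j(r')\le(C_3r^2+o(1))W_j(4),\qquad \|P_j[r]-P_j[r']\|=o\big(W_j(4)^{1/2}\big),
\]
where $C_3=C_3(m)$.
\end{lemma}

\begin{proof}
Put $\delta_j=W_j(4)^{1/2}$, so that $\rho_j\le C\delta_j$. Choose $P_j$ as in Lemma \ref{l:cpt}. Then $E_j\le C\delta_j^2$: otherwise, along a subsequence, that lemma and \eqref{e:We} would give $\delta_j^2\ge W_j(1)\ge cE_j$. By Lemma \ref{l:harm}, $w_j/\delta_j$ subconverges to a harmonic function $w_\infty$. The projection of $(w_\infty)_r$ onto $\Pcal_2$ does not depend on $r$. This proves the second claim.

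Each component $O$ of $\{p\ne0\}$ is a right-angled wedge. Let $\bar\omega_j$ be the value of $\omega_j$ at a fixed point of $O\cap B_1$. By Lemma \ref{l:bulk}, $(\omega_j-\bar\omega_j)/\delta_j$ subconverges locally uniformly in $O\cap B_2$ to a map $\tau$. It satisfies $\tau\perp c$ and $\int_{O\cap B_2}p^2|\nabla\tau|^2<\infty$. The harmonic maps $(u_j-P_j\bar\omega_j)/\delta_j$ converge to $cw_\infty+p\tau$. Hence $p\tau$ is harmonic, and
\[
\dot u_j/\delta_j\to c\,\dot w_\infty+F,\qquad F:=x\cdot\nabla(p\tau)-2p\tau\perp c,
\]
locally uniformly in $O\cap B_2$.

By (D4), $|\dot u_j|^2$ is subharmonic, since it is the limit of $d_Y((u_j)_r,u_j)^2/(r-1)^2$ as $r\to1$. So $|\dot u_j|\le C\delta_j$ in $B_2$, and $F$ is bounded. By Hardy's inequality, $\tau$ is square integrable near each point of the open faces of $O$. Thus $p\tau$ is of class $W^{1,2}$ there and has zero trace. It follows that $F$ also vanishes on the faces. By odd reflection, and since the edge is removable for bounded harmonic functions, $F$ extends harmonically to $B_2$.

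By \eqref{e:HS}, both $\dot w_\infty$ and $F$ have norm at most $C(m)$ in $L^2(B_2,|x|^{-m-4}dx)$. They therefore have no terms of degree at most $2$, and they are bounded by $C(m)|x|^3$ in $B_1$. The first claim follows from \eqref{e:weiss} and dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:slow}]
\emph{Step 1: construction.} The involution $\iota(a_1,\dots,a_Q)=-(a_Q,\dots,a_1)$ is an isometry of $Y^+$ and of $Y$. Since $Q\ge3$, there is a unit vector $c_*\in Y^+$ with $\iota c_*\ne c_*$. Let $p_0=x_1^2-x_2^2$. Put $c=c_*$ on $\{x_1>|x_2|\}\cup\{x_2>|x_1|\}$, and $c=\iota c_*$ on the two opposite wedges.

Choose smooth even functions $\phi_0,\phi_1$ on $\partial B_4$, compactly supported in $\{p_0\ne0\}$, as follows. The function $\phi_0$ has positive mean and is invariant under the exchange of $x_1$ and $x_2$. The function $\phi_1$ has zero mean, and the quadratic part $p_1$ of its harmonic extension satisfies $p_1(e_3)\ne0$. For small $\delta>0$ and $\vartheta\in[0,\pi]$, let $u$ be the minimizer in $B_4$ with trace
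\[
\big(p_0+\delta(\phi_0\cos\vartheta+\phi_1\sin\vartheta)\big)c.
\]
By (D4), $u$ is unique and depends continuously on $\vartheta$ in the uniform norm. Also $d_Y(u,p_0c)\le C\delta$. By uniqueness, $u(-x)=\iota u(x)$, so $h$ is even. Comparing with the homogeneous extension of the trace, and using \eqref{e:We} with $P=p_0$, gives $W(4)\le C\delta^2$.

The solutions for $\vartheta=0$ and $\vartheta=\pi$ differ by a sign and by the exchange of $x_1$ and $x_2$. So we can choose $\vartheta=\vartheta(\delta)$ with $h(0)=0$. The frequency at the origin is then a positive integer. It is not $1$, because $h$ is even, and it is less than $3$, because $W(4)$ is small. So it equals $2$.

By \eqref{e:We} and Lemma \ref{l:harm}, as $\delta\to0$ the functions $(h-p_0)/\delta$ subconverge weakly in $W^{1,2}(B_4)$ to harmonic functions. By \eqref{e:HS}, the limits vanish at the origin. Hence $\cos\vartheta\to0$, and for each fixed $r$
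\begin{equation}\label{e:start}
P[r]=p_0+\delta p_1+o(\delta).
\end{equation}

\emph{Step 2: the blow-up has rank two.} By \eqref{e:f}, $0\le f'\le C\delta^2$ for $t\le\log4$. Integrating the formula for $f''$ over intervals of unit length gives $\rho(t)\le C\delta$ for $t\le0$. By \eqref{e:ode}, the numbers $\sigma_n=\rho(-n\log2)$ satisfy the hypothesis of Lemma \ref{l:seq}, with $S_1\le C\delta^2$. So $u_r$ converges to some $v=p^\delta c^\delta$ as $r\to0$, and $\sup_{r\le4}\|u_r-p_0c\|\to0$ as $\delta\to0$.

Suppose that $p^\delta$ had rank at least three. Then one of the sets $\{\pm p^\delta>0\}$ would be connected, and $c^\delta$ would be constant on it. For small $\delta$ this is impossible, because $v$ is close to $p_0c$ and $c_*\ne\iota c_*$. Thus $p^\delta$ has rank two.

\emph{Step 3: the decay is slow.} Fix $\theta\le\frac14$ with $C_3(4\theta)^2\le\frac1{16}$, and let $a_n=W(4\theta^n)$ for $n\ge0$. Apply Lemma \ref{l:lin} to the maps $u_{\theta^n}$, along arbitrary sequences of $n$ and of $\delta\to0$. We find, for small $\delta$ and all $n$,
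\begin{equation}\label{e:an}
a_{n+1}-a_{n+2}\le a_n/8,\qquad \|P[4\theta^{n+1}]-P[4\theta^{n+2}]\|\le\eps(\delta)\sqrt{a_n},
\end{equation}
where $\eps(\delta)\to0$ as $\delta\to0$. (If $a_n=0$, then $u_{\theta^n}$ is homogeneous and both inequalities are trivial.)

Suppose that $a_{n+1}\le a_n/2$ for all $n$. Summing the second inequality and using \eqref{e:start} gives $p^\delta=p_0+\delta p_1+o(\delta)$. The leading $3\times3$ minor of $p^\delta$ is then $-\delta p_1(e_3)+o(\delta)$. For small $\delta$ this is nonzero, which contradicts Step 2.

So, fixing a small $\delta$, we have $a_{n+1}>a_n/2$ for some $n$. By the first inequality in \eqref{e:an}, the same holds for all larger $n$. Now apply Lemma \ref{l:lin} to $u_{\theta^n}\to v$. For each fixed $l\ge2$ and all large $n$, it gives
\[
a_{n+l}\ge a_{n+1}-a_n/8\ge\tfrac38a_n.
\]
Since $l$ is arbitrary, $r^{-\alpha}W(r)\to\infty$ for every $\alpha>0$. Finally, \eqref{e:weiss} gives $r\partial_r\|u_r\|^2=2\langle u_r,\dot u_r\rangle\ge C^{-1}W(r/2)$. Therefore
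\[
C\|u_r-v\|\ge\|u_r\|^2-\|v\|^2\ge C^{-1}W(r/4),
\]
which completes the proof.
\end{proof}

\end{document}
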